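# Vanishing pairs for general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which periods vanish on all cusp forms of $\mathrm{GL}_n$ over a number field. The period over a subgroup $H$, twisted by a character, vanishes identically if and only if the characteristic polynomial is reducible on the corresponding translate of $\mathfrak h^\perp$. The subgroup need not be spherical or reductive. For reductive $H$ we deduce a complete list. The criterion extends to products of Weil restrictions of general linear groups.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$. Fix a nontrivial character $\psi$ of $F\backslash\mathbb A$, and write $[L]=L(F)\backslash L(\mathbb A)$ for an $F$-group $L$. Let $G$ be a connected reductive group with centre $Z$, and let $H\subset G$ be a connected $F$-subgroup.

Whenever we speak of periods we assume that **$G/ZH$ is quasi-affine**, which guarantees convergence. This holds if $H$ is reductive, or if $ZH/Z$ has no nontrivial $F$-character.

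Let $Z^\infty$ be the identity component of the real points of the maximal $\mathbb Q$-split torus of $\mathrm{Res}_{F/\mathbb Q}Z$, and put $Z_H^\infty=Z^\infty\cap H(\mathbb A)$. Let $\chi:H(\mathbb A)\to\mathbb C^\times$ be a continuous character trivial on $H(F)$. For $\varphi$ in a cuspidal automorphic representation on which $Z_H^\infty$ acts by $\chi$, put
$$\mathcal P(\varphi)=\int_{Z_H^\infty\backslash[H]}\varphi(h)\chi(h)^{-1}\,dh,$$
using right Haar measure. Call $(H,\chi)$ *vanishing* if all these integrals are zero.

### Previous results

Vanishing pairs were introduced by Ash, Ginzburg and Rallis [AGR]. As Prasad notes in the introduction to [P], they gave many examples but no general criterion. The basic reductive examples in general linear groups are:

- $\mathrm{Sp}_{2m}\subset \mathrm{GL}_{2m}$, due to Jacquet and Rallis [JR];
- $\mathrm{GL}_a\times \mathrm{GL}_b\subset \mathrm{GL}_{a+b}$ with $a\ne b$, see [AGR] and [FJ];
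- $\mathrm{Sp}_{2m}\subset \mathrm{GL}_{2m+1}$, stated in [AGR] and proved globally by Lu and Xi [LX], who point out a problem with the earlier local argument. Mukherjee [Mu] proves local vanishing for discrete series.

There are general results on related local questions. Prasad [P] characterizes the symmetric pairs having distinguished *generic* representations. Gourevitch and Sayag [GS] give an archimedean necessary condition for distinction in terms of nilpotent orbits. Neither detects the third example, which has distinguished generic representations at every place. In the other direction, Prasad and Schulze-Pillot [PS] globalize a distinguished supercuspidal representation once one is known to exist.

### New results

There is a unique $F$-homomorphism $\xi:H\to\mathbb G_a$ such that $\chi_v(u)=\psi_v(\xi(u))$ for all places $v$ and all unipotent $u\in H(F_v)$ (see §2). We also write $\xi$ for its differential. It is zero when $H$ is reductive. For $H\subset \mathrm{GL}_n$, define an affine space and a polynomial:
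$$\mathcal M=\{X\in\mathfrak{gl}_n:\operatorname{tr}(XY)=\xi(Y)\text{ for all }Y\in\mathfrak h\},\qquad p=\det(t-X)\in F[\mathcal M][t].$$

**Theorem A.** *Let $G=\mathrm{GL}_n$ with $n\ge2$. The following are equivalent.*

1. *$(H,\chi)$ is vanishing.*
2. *$p$ is reducible over $F$, or equivalently over $\bar F$.*
3. *Some nonzero $F$-rational vector or covector is cyclic for no $X\in\mathcal M(F)$.*
4. *$\mathrm{Hom}_{H(F_v)}(\pi_v,\chi_v)=0$ for every finite place $v$ and every irreducible supercuspidal representation $\pi_v$ of $\mathrm{GL}_n(F_v)$.*

*If these fail, then for every $v$ in a set of positive density there is a cuspidal automorphic representation $\pi$ with nonzero period and $\pi_v$ supercuspidal.*

**Theorem B.** *Let $V=F^n$ with $n\geq2$, let $H\subset \mathrm{GL}(V)$ be connected reductive, and let $\chi$ be arbitrary. Then $(H,\chi)$ is vanishing if and only if there is a decomposition $V=W\oplus W'$ such that either*

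- *$H\supset \mathrm{SL}(W)\times\{1\}$ and $\dim W>\dim W'$, or*
- *$H\supset \mathrm{Sp}(W)\times\{1\}$ for a symplectic form on $W$, and $\dim W'\le1$.*

Thus the example of Lu and Xi is the last reductive one. For instance, $\mathrm{Sp}_{2m}\times \mathrm{GL}_k\subset\mathrm{GL}_{2m+k}$ has nonzero cuspidal periods for $2\le k\le 2m$. So does every irreducible subgroup whose derived group is not $\mathrm{SL}_n$ or $\mathrm{Sp}_n$.

Now let $G=\prod_i\mathrm{Res}_{E_i/F}\mathrm{GL}_{n_i}$. The identity embedding of $E_i$ determines a direct factor $\mathrm{GL}_{n_i}$ of $G_{E_i}$. Let $H_i$ be the identity component of its intersection with $H_{E_i}$. Then $\mathrm{Res}_{E_i/F}H_i$ is a normal subgroup of $H$, so $\chi$ restricts to a character $\chi_i$ of $H_i(\mathbb A_{E_i})$. Let $p_i$ be the polynomial attached to $(H_i,\chi_i)$.

**Theorem C.** *For this $G$, the pair $(H,\chi)$ is vanishing if and only if some $p_i$ is reducible.*

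### Method

Lu and Xi [LX, §4] first prove vanishing over the stabilizer of a vector in $H$, by successive Fourier expansions. They pass from the stabilizer to the symplectic group through the residue of an Epstein series. In §4 we show that this strategy needs only condition (3). We allow arbitrarily many orbits in each Fourier expansion, and replace the residue by an averaging lemma.

The main point, proved in §3, is that this mechanism accounts for *all* vanishing. If (3) fails, then $\mathcal M$ contains large elliptic elements at many places, and these produce cusp forms with nonzero period (§5).

## 2. Preliminaries

**The homomorphism $\xi$.** Take a Levi decomposition $H=L\ltimes U$. On $U(\mathbb A)$ we have $\chi=\psi\circ\xi$ for a unique $F$-homomorphism $\xi:U\to\mathbb G_a$. By uniqueness it is invariant under $H(F)$, hence under $H$. Extend it trivially on $L$.

The character $\chi\cdot(\psi\circ\xi)^{-1}$ factors through $L(\mathbb A)$. It kills unipotent elements, because each unipotent element of $L(F_v)$ lies in an image of the perfect group $\mathrm{SL}_2(F_v)$.

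**Convergence.** Let $H(\mathbb A)^1$ be the common kernel of the absolute values of the $F$-characters of $H$. By the theorem of Borel and Harish-Chandra, $H(F)\backslash H(\mathbb A)^1$ has finite volume. In particular $|\chi|=1$ on $H(\mathbb A)^1$.

Let $\|g\|$ be the infimum over $\gamma\in G(F)$ of the height of $\gamma g$ in $(G/Z)(\mathbb A)$. Put
$$c_N(\varphi)=\sup_{g\in G(\mathbb A)^1}|\varphi(g)|\,\|g\|^N.$$
These numbers are finite for cusp forms [MW, I.2].

**Lemma 2.1.** *Suppose $\varphi$ transforms under $Z^\infty$ by a character $\omega$ extending $\chi|_{Z_H^\infty}$. Then $\int_{Z_H^\infty\backslash[H]}|\varphi\chi^{-1}|\le C\,c_N(\varphi)$, where $C$ and $N$ depend only on $G,H,\chi,|\omega|$.*

*Proof.* Let $\alpha$ be an $F$-character of $ZH/Z$. Every line bundle on the quasi-affine variety $G/ZH$ has a nonzero section. Hence there are an $F$-representation $\rho$ of $G/Z$ and a rational vector $x\ne0$ with $\rho(h)x=\alpha(h)x$ for $h\in H$. Heights of nonzero rational vectors are bounded below, so the identity $\rho(\gamma h)x=\alpha(h)\rho(\gamma)x$ gives $|\alpha(h)|\ll\|h\|^c$.

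Apply this to $\alpha_j^{\pm1}$ for a basis $\alpha_j$ of these characters. The functions $\log|\alpha_j|$ are coordinates on the real vector space $H(\mathbb A)/Z_H^\infty H(\mathbb A)^1$. For large $N$, the integrand is therefore bounded by $c_N(\varphi)$ times an exponentially decreasing function on this space. The fibres have finite volume. ∎

**The groups $R^+$.** For an $F$-subgroup $R$ of $\mathrm{GL}_n$, let $R^+$ be the subgroup generated by the one-parameter groups $\exp(aY)$, with $Y\in\mathrm{Lie}(R)(F)$ nilpotent. It is connected, is normalized by $R(F)$, and has no nontrivial algebraic characters. So $[R^+]$ has finite volume, which we normalize to be $1$.

If $R\subset L$, an absolutely convergent integral over $R(F)\backslash L(\mathbb A)$ may be computed by first integrating over $[R^+]$ on the left. This is integration in stages through the closed unimodular subgroup $R(F)R^+(\mathbb A)$.

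## 3. The algebraic dichotomy

In this section $F$ is any field of characteristic zero, and $V=F^n$ with $n\ge2$. A *pair* $(H,\xi)$ consists of a connected subgroup $H\subset\mathrm{GL}(V)$ and a homomorphism $\xi:H\to\mathbb G_a$. Call it *degenerate* if condition (3) of Theorem A holds.

If $p$ is irreducible, the generic element of $\mathcal M$ has no proper nonzero invariant subspace over $F(\mathcal M)$. Each nonzero vector or covector is then cyclic on a nonempty open subset of $\mathcal M$. Thus
$$\text{degenerate}\ \Longrightarrow\ p\text{ is reducible over }F.\tag{3.1}$$
Since $p$ is monic in $t$, it is irreducible whenever its restriction to some affine subspace is.

Consider the following property.

> **(T)** There is a finite extension $K/F$ such that, for every field $K'\supset K$ and every $s\in K'$, the set $\mathcal M(K')$ contains a matrix with characteristic polynomial $t^n-s$.

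When $F$ is a number field and $v$ is a finite place with uniformizer $\varpi$, consider also the following.

> **(E$_v$)** There is $X_0\in M_n(F_v)$ with irreducible characteristic polynomial such that $\mathcal M(F_v)$ contains a $\mathrm{GL}_n(F_v)$-conjugate of $\varpi^{-j}X_0$ for every $j\ge0$.

Property (T) implies that $p$ is absolutely irreducible: take $K'=\bar F(s)$. It also implies (E$_v$) for every $v$ that splits completely in $K$: take $s=\varpi^{1-nj}$.

**Proposition 3.1.** *If $(H,\xi)$ is not degenerate, then $p$ is absolutely irreducible. If in addition $F$ is a number field, then (E$_v$) holds on a set of places of positive density.*

*If $H$ acts absolutely irreducibly, the pair is degenerate exactly when $[\mathfrak h,\mathfrak h]$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$.*

### 3.1. Subgroups of parabolic subgroups

For a subspace $0\ne U\ne V$, put $\mathfrak n_U=\mathrm{Hom}(V/U,U)\subset\mathrm{End}(V)$ and $N_U=1+\mathfrak n_U$. Under the trace form, $\mathfrak n_U^\perp$ is the stabilizer of $U$. Thus $\mathcal M+\mathfrak n_U=\mathcal M$ if $H$ preserves $U$.

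Call $X$ *transverse* to $U$ if $U$ generates $V$ under $X$ and contains no nonzero $X$-stable subspace. These are rank conditions, so they persist under field extension. The next lemma is a form of the "fixed modes" criterion of linear control theory.

**Lemma 3.2.** *If $X$ is transverse to $U$, then $q(t,B)=\det(t-X-B)$, with $B\in\mathfrak n_U$, is absolutely irreducible.*

*Proof.* Work over $\bar F$. Let $R:U\to V/U$ be the map over $\bar F(t)$ induced by $(t-X)^{-1}$. Then
$$q=\det(t-X)\det(1_U-BR).$$
In suitable bases the second factor is $\det(1-B')$, where $B'$ is a square matrix of independent variables of size $\operatorname{rank}R$. This factor is irreducible or a unit over $\bar F(t)$. By Gauss's lemma it remains to exclude a factor $t-a$ of $q$.

Put $D=a-X$. Transversality gives $\ker D\cap U=0$ and $DV+U=V$. Let $C$ be a complement of $U$. Then $D$ induces a surjection $C\to V/(DU+U)$. Since $\dim C=\dim V/DU$, this surjection lifts to an isomorphism $C\to V/DU$. Every lift is induced by $D-B$ for some $B\in\mathfrak n_U$. For this $B$, the operator $D-B$ is invertible, so $q(a,B)\ne0$. ∎

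Call a pair *subordinate* to $(H,\xi)$ if, over every extension field $K$, each point of its affine space is $\mathrm{GL}_n(K)$-conjugate to a point of $\mathcal M(K)$. This relation is transitive.

**Lemma 3.3.** *Suppose $p$ is irreducible and $H$ preserves $U$, with $0\ne U\ne V$. Choose $X_0\in\mathcal M(F)$ transverse to $U$. Let $\eta:U\to V/U$ be the map induced by $X_0$, and let $H_\eta$ be the identity component of its stabilizer in $H$. Put*
$$H'=H_\eta N_U,\qquad \xi'(h(1+B))=\xi(h)+\operatorname{tr}(X_0B).$$
*Then $(H',\xi')$ is a subordinate pair with irreducible polynomial. Every element of its affine space $\mathcal M'$ induces $\eta$.*

*Proof.* A transverse $X_0$ exists: choose it so that a nonzero vector in $U$ and a nonzero covector vanishing on $U$ are both cyclic.

The form $B\mapsto\operatorname{tr}(X_0B)=\operatorname{tr}(\eta B)$ is $H_\eta$-invariant and agrees with $\xi$ on $\mathfrak h\cap\mathfrak n_U$. So $\xi'$ is a well-defined homomorphism. Elements of $\mathcal M'$ induce $\eta$, and $\mathcal M'\supset X_0+\mathfrak n_U$. Lemma 3.2 gives irreducibility.

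Let $X\in\mathcal M'(K)$, $B\in\mathfrak n_U(K)$ and $Y\in\mathfrak h$. Since $BXB$ and $[Y,B]$ lie in $\mathfrak n_U$,
$$\operatorname{tr}\big((1+B)X(1-B)Y\big)=\operatorname{tr}(XY)+\operatorname{tr}(\eta[Y,B]).$$
The pairing $(Y,B)\mapsto\operatorname{tr}(\eta[Y,B])$ has left kernel $\mathfrak h_\eta$. The form $Y\mapsto\xi(Y)-\operatorname{tr}(XY)$ vanishes on $\mathfrak h_\eta$, so it is represented by some $B$. For this $B$ we have $(1+B)X(1+B)^{-1}\in\mathcal M(K)$. ∎

Iterating this construction leads to a pair of generalized Shalika type.

**Lemma 3.4.** *Suppose $p$ is irreducible and $H$ preserves a proper nonzero subspace. Then there is a factorization $n=dk$, with $k\ge2$, with the following property. For every field $K\supset F$ and all $a_2,\dots,a_k\in M_d(K)$, the set $\mathcal M(K)$ contains a matrix with characteristic polynomial*
$$\det(t^k+a_2t^{k-2}+\dots+a_k).\tag{3.2}$$
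*In particular (T) holds with $K=F$.*

*Proof.* Consider all subordinate pairs with irreducible polynomial, together with a nonzero subspace preserved by the group. Choose one whose subspace $U_1$ has least dimension $d$. Then $d<n$.

Starting from this pair, apply Lemma 3.3 repeatedly. At step $j$, use the subspace $U_j$, obtain a nonzero map $\eta_j:U_j\to V/U_j$, and define $U_{j+1}$ by $U_{j+1}/U_j=\operatorname{im}\eta_j$. We claim that after step $j$:

- the group preserves $U_1\subset\dots\subset U_{j+1}$ and contains $N_{U_1},\dots,N_{U_j}$;
- every element of the affine space induces $\eta_1,\dots,\eta_j$.

Indeed, $\eta_j$ is induced by an element of the previous affine space, so it kills $U_{j-1}$. Hence $N_{U_i}$ fixes $\eta_j$ for $i<j$. It therefore survives step $j$, with the same homomorphism to $\mathbb G_a$. Both $N_{U_j}$ and the stabilizer of $\eta_j$ in the previous group preserve the extended flag. This proves the claim.

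The process stops with $U_k=V$, where $k\ge2$. The final group $\tilde H$ preserves the flag and contains the unipotent radical $N_Q$ of its stabilizer $Q$. It fixes each $\eta_i$, because a homomorphism to $\mathbb G_a$ is invariant under conjugation. Thus the surjections
$$U_1\to U_2/U_1\to\dots\to U_k/U_{k-1}$$
are $\tilde H$-equivariant. By minimality $U_1$ is irreducible under $\tilde H$, so they are isomorphisms.

Split the flag and use these isomorphisms to identify $V$ with $U_1^{\oplus k}$. Then $\tilde H=H_0\ltimes N_Q$, with $H_0\subset \mathrm{GL}_d$ embedded diagonally. The group $H_0$ acts irreducibly, so it is reductive and has no nonzero homomorphism to $\mathbb G_a$.

The final affine space therefore contains every block matrix with identity blocks on the subdiagonal, zero blocks below the subdiagonal and on the diagonal, and arbitrary blocks above the diagonal. Block companion matrices give (3.2). To obtain $t^n-s$, take $a_i=0$ for $i<k$ and let $-a_k$ have characteristic polynomial $t^d-s$. ∎

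This proves Proposition 3.1 when $H$ preserves a proper nonzero subspace $U$. Indeed, if the pair is not degenerate, some $X\in\mathcal M(F)$ has a cyclic vector in $U$ and a cyclic covector vanishing on $U$. Such an $X$ is transverse to $U$. Lemma 3.2 shows that $p$ is irreducible, and Lemma 3.4 gives (T).

### 3.2. Irreducible subgroups

**Lemma 3.5.** *Over $\bar F$, let $\mathfrak l\subset\mathrm{End}(W)$ be a subspace containing no nilpotent element of rank one. Then $\det(t-X)$ is irreducible on $\mathfrak l^\perp$.*

*Proof.* For each line $\ell\subset W$, the map $\mathfrak l^\perp\to\mathrm{Hom}(\ell,W/\ell)$ is surjective, because its transpose $\mathrm{Hom}(W/\ell,\ell)\to\mathrm{End}(W)/\mathfrak l$ is injective. Hence
$$I=\{(\ell,X)\in\mathbb P(W)\times\mathfrak l^\perp:X\ell\subset\ell\}$$
is a vector bundle over $\mathbb P(W)$, of total dimension $\dim\mathfrak l^\perp$. It maps onto the hypersurface $\det(t-X)=0$, which is therefore irreducible.

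The surjection $I\to\mathfrak l^\perp$ is generically étale. The tangent space to its fibre at an eigenline $\ell$ with eigenvalue $a$ is $\mathrm{Hom}(\ell,\ker(X-a\mid W/\ell))$. So a general $X$ has simple eigenvalues, and the polynomial is squarefree. ∎

**Lemma 3.6.** *Over $\bar F$, let $\mathfrak s\subset\mathfrak{sl}(V)$ be simple and irreducible. If it contains a nonzero nilpotent element of rank at most $2$, then it is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, or it preserves a nondegenerate symmetric form.*

*Proof.* A root vector for the highest root $\beta$ lies in the closure of every nonzero nilpotent orbit, so it has rank at most $2$. The nontrivial part of $V$ under the corresponding $\mathfrak{sl}_2$ is therefore the three-dimensional module, or one or two copies of the standard module.

In the first case all weights, hence all roots, pair evenly with $\beta^\vee$. This forces $\mathfrak s=\mathfrak{sl}_2$, and $V$ is its orthogonal three-dimensional module.

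Otherwise the highest weight pairs to $1$ with $\beta^\vee$, so it is fundamental. The Dynkin index $\frac12\operatorname{tr}_V((\beta^\vee)^2)$ is $1$ or $2$. We use Dynkin's table of indices of fundamental representations [D], up to isomorphisms of Lie algebras. Those of index $1$ are the standard representations of $\mathfrak{sl}$ and $\mathfrak{sp}$. Those of index $2$ are the standard representations of $\mathfrak{so}_m$ for $m\ge5$, the spin representation of $\mathfrak{so}_7$, and the seven-dimensional representation of $G_2$. All those of index $2$ are orthogonal. ∎

*End of the proof of Proposition 3.1.* Suppose $H$ acts irreducibly over $F$. Then $H$ is reductive and $\mathcal M=\mathfrak h^\perp$. Property (T) holds if, in some basis of $V_{\bar F}$, the space $\mathfrak h^\perp$ contains all the matrices
$$C_s=E_{21}+E_{32}+\dots+E_{n,n-1}+sE_{1n}.$$

*Case 1: $V_{\bar F}$ is reducible.* Its irreducible summands are Galois conjugate up to isomorphism, so they have equal dimensions. Order a basis so that cyclically consecutive vectors lie in different summands. Then $C_s\in\mathfrak h^\perp$.

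In the remaining cases $\mathfrak s=[\mathfrak h,\mathfrak h]$ is absolutely irreducible, and $\mathfrak h\subset\mathfrak s+F\cdot1$. We work over $\bar F$.

*Case 2: $\mathfrak s=\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$.* Every $X\in\mathfrak h^\perp$ is scalar in the first case, and self-adjoint for the symplectic form in the second. In the second case the vectors $X^ix$ span an isotropic subspace, for every $x$. So no vector is cyclic, and the pair is degenerate.

*Case 3: $\mathfrak s$ preserves a nondegenerate symmetric form.* Choose a basis in which the form has ones on the antidiagonal and zeros elsewhere. Then $C_s$ is self-adjoint and traceless, so it lies in $\mathfrak h^\perp$.

*Case 4: $\mathfrak s$ is not simple.* Then $V=\bar F^a\otimes\bar F^b$ with $2\le a\le b$, and $\mathfrak h\subset\mathfrak{gl}_a\otimes1+1\otimes\mathfrak{gl}_b$. By Case 3 we may assume $b\ge3$.

Index the tensor basis by $\{1,\dots,a\}\times\mathbb Z/b$. Let $D_j$ be the list $(1,1+j),\dots,(a,a+j)$. Concatenate $D_0,D_1,\dots,D_{b-1}$ if $a\ge3$, and $D_0,D_{-1},\dots,D_{1-b}$ if $a=2$. Cyclically consecutive indices differ in both coordinates, so $C_s\in\mathfrak h^\perp$.

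*Case 5: none of the above.* By Lemma 3.6, nonzero nilpotent elements of $\mathfrak s$ have rank at least $3$. Let $\Gamma\subset S_n$ be the Galois group of $\det(t-X)$ over $\bar F(\mathfrak s^\perp)$. It is transitive by Lemma 3.5. We show that $\Gamma=S_n$.

Let $x\in V$ and $w\in V^*$ be highest weight vectors, and put $\ell=\bar Fx$. The rank-one nilpotent $x\otimes w$ spans a weight space of $\mathrm{End}(V)=\mathfrak s\oplus\mathfrak s^\perp$. It is not in $\mathfrak s$, so it is in $\mathfrak s^\perp$. Thus $\ell\subsetneq\mathfrak s\ell\subset\ker w$.

Let $L\subset\mathrm{GL}(V/\ell)$ be the image of the parabolic subgroup of $[H,H]$ stabilizing $\ell$. It preserves the proper nonzero subspace $\mathfrak s\ell/\ell$. Its Lie algebra $\mathfrak l$ has no rank-one nilpotent: by Jordan decomposition, such an element would lift to a nilpotent of rank at most $2$ in $\mathfrak s$. Lemmas 3.5 and 3.4 therefore apply to $(L,0)$, and give a factorization $n-1=dk$ with $k\ge2$.

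Over any extension field, each $\bar X\in\mathfrak l^\perp$ is induced by some $X\in\mathfrak s^\perp$ with $X\ell=0$. To see this, consider the form $Y\mapsto\operatorname{tr}(\bar X\,Y|_{V/\ell})$ on the stabilizer of $\ell$ in $\mathrm{End}(V)$. It vanishes on the intersection with $\mathfrak s$. Extend it to a form on $\mathrm{End}(V)$ vanishing on $\mathfrak s$, and let $X$ represent the extension.

Now use (3.2) over $\bar F(s)$. The following are characteristic polynomials of elements of $\mathfrak s^\perp$:

- $t(t^{n-1}-s)$;
- $t\,g_1\cdots g_d$, for any monic polynomials $g_i$ of degree $k$ whose roots sum to zero.

Choose the second so that two roots of $g_1$ are $c\pm\sqrt s$ with $c\in\bar F$, and the remaining roots of the product are distinct elements of $\bar F$.

The Galois group of a separable specialization embeds in $\Gamma$ as a permutation group. Hence $\Gamma$ contains an $(n-1)$-cycle and a transposition. It is therefore doubly transitive and contains all transpositions, so $\Gamma=S_n$.

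Subtracting the scalar $\operatorname{tr}(X)/n$ maps $\mathfrak s^\perp$ into $\mathfrak h^\perp$ and does not change splitting fields. So $p$ is absolutely irreducible. If $F$ is a number field, Hilbert's irreducibility theorem gives $X_0\in\mathfrak h^\perp(F)$ whose characteristic polynomial has Galois group $S_n$. By Chebotarev's theorem, this polynomial stays irreducible at a set of places of positive density. Since $\mathfrak h^\perp$ is a linear space, (E$_v$) holds at these places. ∎

## 4. Degenerate pairs have vanishing periods

From now on $F$ is again a number field.

**Lemma 4.1.** *Let $L\subset R$ be $F$-groups such that $[L]$ and $[R]$ have volume $1$. Let $f$ be bounded and continuous on $[R]$. If $\int_{[L]}f(lr)\,dl=0$ for all $r\in R(\mathbb A)$, then $\int_{[R]}f=0$.*

*Proof.* We use the mean ergodic argument of Alaoglu and Birkhoff. The closed convex hull of the right translates of $f$ in $L^2([R])$ has a unique element of least norm. That element is invariant, so it is the constant $c=\int_{[R]}f$.

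Choose convex combinations $f_j$ of translates converging to $c$ in $L^2$. Convolve them on the right with a fixed function in $C_c(R(\mathbb A))$ of integral $1$. The resulting functions are uniformly bounded, converge to $c$ at every point, and have integral zero over $[L]$. Dominated convergence gives $c=0$. ∎

**Proposition 4.2.** *Let $H\subset\mathrm{GL}_n$ and suppose $(H,\xi)$ is degenerate. Then condition (4) of Theorem A holds. Moreover, for every cusp form $\varphi$ and every $g\in\mathrm{GL}_n(\mathbb A)$,*
$$\int_{[H^+]}\varphi(hg)\chi(h)^{-1}dh=0.\tag{4.1}$$

*Proof.* After conjugating, and applying $g\mapsto{}^tg^{-1}$ if necessary, we may assume:
$$e_n^*=(0,\dots,0,1)\text{ is cyclic for no }X\in\mathcal M.\tag{4.2}$$
This is a polynomial identity on $\mathcal M$, so it holds over every extension field. Let $P_k\subset\mathrm{GL}_k$ be the mirabolic subgroup, the stabilizer of $e_k^*$. Condition (4.2) is preserved when the pair is conjugated by an element of $P_n$.

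Let $N$ be the upper unitriangular group. Write $\theta$ for the sum of the superdiagonal entries, on both $N$ and its Lie algebra $\mathfrak n$. Condition (4.2) implies
$$\xi\ne\theta\quad\text{on }\mathfrak h\cap\mathfrak n.\tag{4.3}$$
Otherwise the two forms would have a common extension to $\mathfrak{gl}_n$. It would be represented by some $X\in\mathcal M$ with ones on the subdiagonal and zeros below it. But $e_n^*$ is cyclic for such a matrix.

*The local statement.* The restriction of a supercuspidal $\pi_v$ to $P_n(F_v)$ is compactly induced from the character $\psi_v\circ\theta$ of $N(F_v)$ (Gelfand–Kazhdan; see [BZ, §5]). A nonzero $(H(F_v),\chi_v)$-equivariant functional would thus give a nonzero distribution on $P_n(F_v)$, equivariant under $N(F_v)\times(H\cap P_n)(F_v)$.

For an algebraic action, the existence of such a distribution implies that some orbit carries one [BZ, Theorems 6.9 and 6.15]. For the orbit of $\gamma$, this requires $\chi_v(u)=\psi_v(\theta(\gamma u\gamma^{-1}))$ for all $u\in(H\cap\gamma^{-1}N\gamma)(F_v)$, since modular characters are trivial on unipotent elements. This contradicts (4.3) for the conjugate pair.

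*The global statement.* Let $N_k$ be the unipotent radical of the standard parabolic subgroup of type $(k,1,\dots,1)$. Put $S_k=P_kN_k$, with $P_k$ in the upper left corner, and
$$\varphi_k(g)=\int_{[N_k]}\varphi(ug)\psi(-\theta(u))\,du.$$
Thus $S_1=N$, $S_n=P_n$ and $\varphi_n=\varphi$. The function $\varphi_k$ is left $S_k(F)$-invariant. We prove by induction on $k$, simultaneously for all $(H,\chi)$ satisfying (4.2) and all $g$, that
$$\int_{[(H\cap S_k)^+]}\varphi_k(lg)\chi(l)^{-1}dl=0.\tag{4.4}$$

For $k=1$, the integral is $\varphi_1(g)$ times the integral of $\psi\circ(\theta-\xi)$ over $[H\cap N]$. It vanishes by (4.3).

Let $k\ge2$ and put $L=(H\cap S_k)^+$. We have $S_k=\mathrm{GL}_{k-1}\ltimes N_{k-1}$. Write $\bar s$ for the image of $s\in S_k$ in $\mathrm{GL}_{k-1}$, and put $e=e_{k-1}^*$. The map $\gamma\mapsto e\bar\gamma$ identifies $S_{k-1}(F)\backslash S_k(F)$ with $F^{k-1}\setminus\{0\}$.

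Write the unipotent radical of $P_k$ as $\{u(x)\}$, with $x$ a column vector of length $k-1$. Expand $\varphi_k$ in a Fourier series along it. The constant term vanishes by cuspidality, so
$$\varphi_k(g)=\sum_{\gamma\in S_{k-1}(F)\backslash S_k(F)}\varphi_{k-1}(\gamma g),$$
and the sum converges absolutely.

To justify unfolding we smooth this expansion. Let $\kappa\ge0$ be a Schwartz–Bruhat function on $\mathbb A^{k-1}$ of integral $1$, such that $\hat\kappa(y)=\int\kappa(x)\psi(yx)\,dx$ has compact support $C$. For $l\in L(\mathbb A)$,
$$\int\varphi_k(lu(x)g)\kappa(x)\,dx=\sum_\gamma\varphi_{k-1}(\gamma lg)\,\hat\kappa(e\bar\gamma\bar l).\tag{4.5}$$

We claim that the sum of the absolute values on the right is bounded in $l$. Choose a compact set $\Omega$ with $F+\Omega=\mathbb A$, and put
$$\Theta(s)=\#\{y\in F^n:ys\in C\times\Omega^{n-k+1}\}.$$
For $u\in N_{k-1}(\mathbb A)$, the lower right block of $ul$ is unitriangular. So any $y'\in F^{k-1}$ with $y'\bar l\in C$ extends, one coordinate at a time, to a vector counted by $\Theta(ul)$. Thus (4.5) has at most $\Theta(ul)$ nonzero terms, for every such $u$. Each term is bounded by $\sup_u|\varphi(ulg)|$. The whole sum is therefore bounded by
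$$\sup_{s\in\mathrm{SL}_n(\mathbb A)}\Theta(s)|\varphi(sg)|.$$
This is finite, since $\Theta$ has moderate growth and $\varphi$ decreases rapidly. The claim follows.

Since $[L]$ has finite volume, we may integrate (4.5) against $\chi^{-1}$ and unfold over the $L(F)$-orbits. Put $L_\gamma=L\cap\gamma^{-1}S_{k-1}\gamma$. The orbit of $\gamma$ contributes
$$\int_{L_\gamma(F)\backslash L(\mathbb A)}\varphi_{k-1}(\gamma lg)\,\hat\kappa(e\bar\gamma\bar l)\,\chi(l)^{-1}dl.$$
Integrate first over $[L_\gamma^+]$. The factor $\hat\kappa(e\bar\gamma\bar l)$ is left invariant under $L_\gamma(\mathbb A)$, and
$$\gamma L_\gamma^+\gamma^{-1}=(\gamma H\gamma^{-1}\cap S_{k-1})^+.$$
So the inner integral vanishes, by the induction hypothesis for the conjugate pair.

Now let $\kappa$ run through an approximate identity. The left side of (4.5) converges pointwise and boundedly to $\varphi_k(lg)$. This proves (4.4).

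Finally, (4.1) follows from the case $k=n$ of (4.4) and Lemma 4.1, applied to $(H\cap P_n)^+\subset H^+$. ∎

## 5. Construction of nonzero periods

We obtain cuspidal test functions from elliptic elements, as in [BP]. We then globalize by Poincaré series, as in [PS].

**Lemma 5.1.** *Let $H\subset\mathrm{GL}_n$ and assume (E$_v$). Then there are an open pro-$p$ subgroup $J\subset\mathrm{GL}_n(F_v)$, with $p$ here the residue characteristic, and a smooth character $\vartheta$ of $J$ such that:*

1. *$\vartheta$ is nontrivial on the intersection of $J$ with the unipotent radical of every proper parabolic subgroup;*
2. *$\vartheta=\chi_v$ on $J\cap H(F_v)$.*

*Every irreducible smooth representation containing $\vartheta$ is supercuspidal.*

*Proof.* Put $\Lambda=M_n(\mathcal O_v)$. Below, $c$ denotes constants independent of $m$. For large $m$, the formula
$$\vartheta_m(1+Y)=\psi_v(\varpi^{-3m}\operatorname{tr}(X_0Y))$$
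defines a character of $J_m=1+\varpi^{2m}\Lambda$. We may replace $Y$ by $\log(1+Y)$ in this formula, since the difference lies in $\varpi^{4m-c}\Lambda$.

Suppose $\vartheta_m$ is trivial on $J_m\cap N_U$ for some proper nonzero subspace $U\subset F_v^n$. The trace form on $\Lambda$ is perfect, and $\mathfrak n_U\cap\Lambda$ is a direct summand. Hence $X_0\in\mathfrak n_U^\perp+\varpi^{m-c}\Lambda$, with $c$ independent of $U$. This is impossible for large $m$, because irreducibility of the characteristic polynomial is an open condition. So $(J_m,\vartheta_m)$ and all its conjugates satisfy (1).

By (E$_v$), some conjugate $(J,\vartheta)$ has the form $\vartheta(j)=\psi_v(\operatorname{tr}(X\log j))$ with $X\in\mathcal M(F_v)$. Let $h\in J\cap H(F_v)$ have Jordan decomposition $h_sh_u$. The element $h_s$ lies in a maximal $F_v$-torus of $H$, and its eigenvalues are within $|\varpi|^{2m}$ of $1$.

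There are finitely many $H(F_v)$-conjugacy classes of maximal tori, and on each torus the topology is given by the eigenvalues. Hence $\chi_v(h_s)=1$ for large $m$, independently of the chosen conjugate. Moreover $\log h_s$ lies in the Lie algebra of the torus, where $\xi$ vanishes. Therefore
$$\vartheta(h)=\psi_v(\xi(\log h_u))=\chi_v(h_u)=\chi_v(h),$$
which proves (2).

Finally, suppose a $(J,\vartheta)$-eigenfunction in a representation induced from a proper parabolic subgroup $Q$ is nonzero at $g$. Then $\vartheta$ is trivial on $J\cap g^{-1}N_Qg$, contradicting (1). ∎

**Lemma 5.2.** *Let $G,H,\chi$ be as in §1, and let $S$ be a finite set of finite places. Let $\vartheta$ be a smooth character of a compact open subgroup $J\subset G(F_S)$, equal to $\chi$ on $J\cap H(F_S)$. Suppose $\vartheta$ is nontrivial on $J\cap gN_Q(F_S)g^{-1}$ for every proper $F$-parabolic subgroup $Q$ and every $g\in G(F_S)$. Then some cuspidal automorphic representation containing $\vartheta$ has nonzero period.*

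*Proof.* Take $f=f_\infty\otimes\vartheta1_J\otimes1_{J'}$. Here $J'$ is a compact open subgroup at the remaining finite places, with $\chi$ trivial on its intersection with $H$. The function $f_\infty\ge0$ is smooth, positive at $1$, and supported near $1$. Put
$$\Phi(g)=\sum_{\gamma\in G(F)}f(\gamma g).$$
This function is smooth and compactly supported on $[G]$. It is cuspidal, because $\int_{N_Q(F_S)}(\vartheta1_J)(aub)\,du=0$ for all $a,b\in G(F_S)$. Unfolding gives
$$\int_{[H]}\Phi\chi^{-1}=\sum_{\gamma\in G(F)/H(F)}\int_{H(\mathbb A)}f(\gamma h)\chi(h)^{-1}dh.$$

The variety $G/H$ is affine over $G/ZH$, hence quasi-affine. So $H$ is the stabilizer of a rational vector $x$ in a representation of $G$. A coset $\gamma$ contributes only if the rational vector $\gamma x$ lies in the compact set $\operatorname{supp}(f)x$. After shrinking the support of $f_\infty$, only the identity coset contributes, and its contribution is nonzero.

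Let $\omega$ run over the characters of $Z^\infty$ that extend $\chi|_{Z_H^\infty}$ and have a fixed absolute value. Put $\Phi_\omega(g)=\int_{Z^\infty}\Phi(zg)\omega(z)^{-1}dz$. Each $c_N(\Phi_\omega)$ decreases rapidly in $\omega$. By Fourier inversion and Lemma 2.1,
$$\int\mathcal P(\Phi_\omega)\,d\omega=\int_{[H]}\Phi\chi^{-1}\ne0.$$
So $\mathcal P(\Phi_\omega)\ne0$ for some $\omega$.

Up to a twist, $\Phi_\omega$ is a smooth vector in the cuspidal $L^2$-space. That space is a discrete sum of irreducible representations. The expansion of a smooth vector converges in the smooth topology, in which the seminorms $c_N$ are continuous on cuspidal functions. By Lemma 2.1, some component of $\Phi_\omega$ has nonzero period. Every component transforms under $J$ by $\vartheta$. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

Conditions (2) and (3) are equivalent by (3.1) and Proposition 3.1. The same statements show that reducibility over $F$ and over $\bar F$ agree.

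If (3) holds, Proposition 4.2 gives (4). It also gives (1), on integrating first over $[H^+]$.

If (3) fails, then (E$_v$) holds on a set of places of positive density. For each such $v$, Lemmas 5.1 and 5.2 give a cuspidal $\pi$ with nonzero period and $\pi_v$ supercuspidal. The period yields a nonzero element of $\mathrm{Hom}_{H(F_v)}(\pi_v,\chi_v)$. So (1) and (4) both fail. ∎

*Remark.* If $H$ lies in a proper $F$-parabolic subgroup, Lemma 3.4 shows that the last assertion of Theorem A holds at every finite place. One should not expect this for all $H$: for odd $n$, tame supercuspidal representations are not distinguished by non-split orthogonal groups [HL].

### Proof of Theorem B

Here $\mathcal M=\mathfrak h^\perp$. Suppose first that $H$ contains one of the listed groups. If $W'=0$, the pair is degenerate by Proposition 3.1. Otherwise write $X\in\mathfrak h^\perp$ in blocks, with $X_1\in\mathrm{End}(W)$ and $B:W'\to W$ as its first block row. The subspace
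$$W'+\sum_{i\ge0}X_1^iBW'$$
is $X$-stable.

In the special linear case $X_1$ is scalar, so this subspace has dimension at most $2\dim W'<n$. In the symplectic case $X_1$ is self-adjoint, so it has dimension at most $1+\frac12\dim W<n$. No vector of $W'$ is cyclic, and Theorem A gives vanishing.

Conversely, suppose $p$ is reducible. Decompose $V_{\bar F}$ into irreducible summands, and let $W$ be one of largest dimension $m$.

If $m\le n/2$, a basis adapted to the summands can be ordered cyclically so that neighbours lie in different summands. This is clear for $n=2$. For $n\ge3$ it follows from Dirac's theorem that a graph on $n$ vertices with minimum degree at least $n/2$ has a Hamiltonian cycle. Then $C_s\in\mathfrak h^\perp$, so $p$ is irreducible, a contradiction.

Thus $m>n/2$. The summand $W$ and its $H$-stable complement $W'$ are unique, hence defined over $F$. Put $b=\dim W'<m$, and let $\mathfrak s$ be the image of $[\mathfrak h,\mathfrak h]$ in $\mathfrak{sl}(W)$. We claim that either $\mathfrak s=\mathfrak{sl}(W)$, or $\mathfrak s=\mathfrak{sp}(W)$ and $b\le1$. For $b=0$ this follows from Proposition 3.1.

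Suppose $b\ge1$ and the claim fails. Over $\bar F$ there is then a diagonalizable $X_1\in\mathrm{End}(W)$, orthogonal to the image of $\mathfrak h$, whose eigenvalues have multiplicity at most $b$:

- If $\mathfrak s\ne\mathfrak{sp}(W)$, Proposition 3.1 applied to the image of $H$ in $\mathrm{GL}(W)$ gives one with simple eigenvalues.
- If $\mathfrak s=\mathfrak{sp}(W)$, then $b\ge2$. Take a traceless diagonalizable self-adjoint operator whose eigenvalues have multiplicity $2$.

A general map $B:W'\to W$ is injective, and its image projects onto every eigenspace of $X_1$. Thus
$$X=\begin{pmatrix}X_1&B\\0&0\end{pmatrix}\in\mathfrak h^\perp$$
is transverse to $W'$. By Lemma 3.2, $p$ is irreducible. This contradiction proves the claim.

Finally, $\mathfrak s$ is the image of a simple ideal of $\mathfrak h$. That ideal acts trivially on $W'$, because $\mathfrak{sl}_m$ and $\mathfrak{sp}_m$ have no nontrivial representation of dimension less than $m$. In the symplectic case the invariant form is unique up to scalar, so it can be taken over $F$. Hence $H$ contains one of the listed groups. ∎

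### Proof of Theorem C

Suppose $p_i$ is reducible. Then $n_i\ge2$, and the pair attached to $(H_i,\chi_i)$ is degenerate by Proposition 3.1. The group $\mathrm{Res}_{E_i/F}H_i^+$ is normalized by $H(F)$, so we may integrate first over its adelic quotient. That integral vanishes by Proposition 4.2 over $E_i$.

Suppose instead that every $p_i$ is irreducible. For each $i$ with $n_i\ge2$, property (E$_w$) holds for $(H_i,\chi_i)$ on a set of places of $E_i$ of positive density. Choose such places $w_i$ above distinct places $v_i$ of $F$, with $E_{i,w_i}=F_{v_i}$. Require also that the residue characteristic of $w_i$ be prime to the number of geometric components of $H_{E_i}\cap\mathrm{GL}_{n_i}$.

Write $G(F_{v_i})=\mathrm{GL}_{n_i}(E_{i,w_i})\times G_i'$. Let $(J_i,\vartheta_i)$ be given by Lemma 5.1 in the first factor. The condition on the residue characteristic gives $J_i\cap H(F_{v_i})\subset H_i(E_{i,w_i})$. Thus $\vartheta_i=\chi$ on $J_i\cap H(F_{v_i})$.

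Extend $\vartheta_i$ trivially to $J_i\times J_i'$, where $J_i'\subset G_i'$ is a compact open subgroup. By compactness and continuity, it equals $\chi$ on $(J_i\times J_i')\cap H(F_{v_i})$ once $J_i'$ is small enough.

Every proper $F$-parabolic subgroup of $G$ is proper in some factor. Hence the product of these characters satisfies the hypotheses of Lemma 5.2, and the period is nonzero on some cusp form. ∎
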